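\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mr}{Main result}

\newenvironment{pf}{\begin{proof}[\normalfont\bfseries Proof]}{\end{proof}}

\newcommand{\bQ}{{\mathbb{Q}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\bZ}{{\mathbb{Z}}}
\newcommand{\bC}{{\mathbb{C}}}
\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Squares in arithmetic progression in almost every degree]
{Squares in arithmetic progression over number fields of almost every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S(d)$ be the least length for which no number field of degree $d$
contains a non-constant arithmetic progression of squares. Xarles proved that
$S(d)$ is finite and predicted that it is $O(\log d)$. We prove that $S(d)$
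lies between $(1-o(1))\log_2 d$ and $(3+o(1))\log_2 d$ for almost all $d$. The
powers of $2$ are true exceptions.
\end{abstract}

\maketitle

How long can an arithmetic progression of squares be in a number field of
degree $d$? Let $S(d)$ be the least integer such that no field of degree $d$
contains $S(d)$ squares in non-constant arithmetic progression. The theorem of
Fermat and Euler says that $S(1)=4$. Xarles \cite{Xa} proved that $S(d)$ is
always finite and that $S(2)=6$, and Bremner and Siksek \cite{BS} proved that
$S(3)=5$. Some families of quadratic extensions of number fields have been
treated recently in \cite{GJ} and \cite{GJT}.

Progressions of $n+1$ squares are the points of a curve $C_n$ of genus
$(n-3)2^{n-2}+1$. Xarles showed that its gonality is at least $2^{n-1}/n$. By
the theorems of Faltings and Frey \cite{Fr}, it then has only finitely many
points of degree less than $2^{n-2}/n$. This gives no bound for $S(d)$, because
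it says nothing about those finitely many points. It did lead him to predict
that $S(d)=O(\log d)$ \cite[Section 3]{Xa}. We prove this prediction for almost
all $d$, and show that it cannot hold for all $d$.

\begin{mr}
The inequalities
$$\log_2 d-\log_2\log_2 d\ \le\ S(d)\ \le\ 3\log_2 d+25\log_2\log_2 d$$
hold for all but $O(X(\log\log X)^5/\log X)$ integers $d\le X$. Among the
exceptions, $O(X\exp(-c(\log X)^{1/4}))$ are odd, for some $c>0$, and
$O((\log X)^5)$ are prime.

On the other hand, $S(2^j)\ge(2+o(1))\,j\log j$ as $j\to\infty$.
\end{mr}

The lower bounds are easy. The upper bound comes from counting the points that
Frey's criterion leaves undetermined. By a closed point we mean a Galois orbit
of algebraic points; its degree is its cardinality.

\begin{thm}\label{count}
For all large $n$, the curve $C_n$ has $O(n^42^n)$ closed points of degree at
most $\theta_n:=2^{n/3}/n^8$.
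\end{thm}

The constant progressions already give $2^n$ rational points, so this is sharp
up to the factor $n^4$. By comparison, the general quantitative forms of
Faltings' theorem, due to R\'emond \cite{Re} and to Gao, Ge and K\"uhne
\cite{GGK}, are exponential in the Mordell--Weil rank, and the bound given by
descent for that rank is itself exponential in $n$. Since $2^n$ sign changes act
on $C_n$, Theorem \ref{count} leaves room for only $O(n^4)$ odd degrees below
$\theta_n$. This is the source of the main result.

The proof follows the plan of Mumford \cite{Mu} and Vojta \cite{Vo}, in the form
given by Bombieri \cite{Bo}, but we apply it to the sums of Galois orbits. Two
things are needed to make this work in exponentially large degree. One is a
Mumford inequality whose error term is exponentially small. The other is a Vojta
inequality that holds in mean square over the sign changes. The closest earlier
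use of automorphisms together with an explicit gap principle and spherical codes
is that of Garcia-Fritz and Pasten \cite{GP}. The idea that a long progression
gives many points on one curve is in Bombieri, Granville and Pintz \cite{BGP}.
All results are unconditional. In particular we do not use the recently
announced effective height inequalities described in \cite[Section 1.3]{Wu}.

Section 1 sets up the curves and bounds the rank of their Jacobians. Sections 2
and 3 contain the two inequalities. We prove Theorem \ref{count} in Section 4
and the main result in Section 5. The last section says what remains open.

\section{The curves $C_n$ and their Jacobians}

Until the end of Section 4, $n$ is larger than an absolute constant and $N=2^n$.
Implied constants are absolute and effective.

The curve $C=C_n\subset\bP^n$ is given by the equations
$X_{i-1}^2-2X_i^2+X_{i+1}^2=0$ for $0<i<n$. It is smooth and has good reduction
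at the primes $p>n$ \cite[Lemma 1]{Xa}. If $X_i^2=a+ir$, put $z=r/a$ and
$y_i=X_i/X_0$. The affine part $X_0\ne0$ is then
$$y_i^2=1+iz\qquad(1\le i\le n).$$
The group $G=\{\pm1\}^n$ acts by changing the signs of the $y_i$, and
$z\colon C\to\bP^1$ is the quotient map, of degree $N$. Let $\gamma_i\in G$
change only the sign of $y_i$. The branch points are $\infty$ and the $-1/i$.
There are $(n+1)N/2$ ramification points, each with stabilizer of order $2$, and
the canonical class has degree $(n-3)N/2$. All other points will be called
\emph{unramified}. Points with $z=0$ are called \emph{trivial}; they are the
constant progressions.

Let $p$ denote a prime or $\infty$, with $\bC_\infty=\bC$. For data defined over
a number field $K$, the symbol $\sum_v$ means $1/[K:\bQ]$ times the sum over all
$p$ and all embeddings $v\colon K\to\bC_p$. Thus $h(x)=\sum_v\log^+|x|_v$ is the
Weil height. We put $h(P)=h(z(P))$, and use the same notation for closed points.

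Let $F=z^*(\infty)$ and let $J$ be the Jacobian of $C$. A divisor $D$ determines
the vector $[D]=D-\frac{\deg D}{N}F$ in $J(\overline\bQ)\otimes\bR$. We write
$\langle D,D'\rangle$ for the N\'eron--Tate product of $[D]$ and $[D']$, and
$\|D\|$ for the norm of $[D]$. The group $G$ acts by isometries, and
$\sum_{\eps\in G}[\eps P]=0$ for every point $P$. If $D$ is a closed point, then
$[D]\in J(\bQ)\otimes\bR$.

\begin{lem}\label{rank}
The rank of $J(\bQ)$ is at most $n^2N$.
\end{lem}

\begin{pf}
Decomposing under the characters of $G$, we see that $J$ is isogenous to the
product of the Jacobians $J_T$ of the curves $y^2=\prod_{i\in T}(1+iz)$, for
$\emptyset\ne T\subset\{1,\dots,n\}$. Each $J_T$ has dimension at most $n/2$,
rational $2$-torsion, and good reduction at all $p>n$. So $J_T(\bQ)/2J_T(\bQ)$
embeds in a product of at most $n$ copies of the subgroup of $\bQ^*/\bQ^{*2}$
generated by $-1$ and the primes $p\le n$. Hence $J_T(\bQ)$ has rank at most
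$n^2$.
\end{pf}

We will need some discs on $C$ over $\bC_p$. Put $r_p=\min(1,|4|_p)$. For
$|s|<r_p$ the binomial series $\sqrt{1+s}$ converges, and
\begin{equation}\label{sqrt}
|1+\sqrt{1+s}|\ge\min(1,|2|_p).
\end{equation}
Each connected component of the preimage in $C$ of one of the following sets is
an open disc $|w|<R$. We call these components \emph{standard discs}.
\begin{itemize}
\item[(I)] The set $|z-x|<R_p(x):=r_p\min(1,\min_i|x+1/i|)$, where $x$ is not a
branch point. Here $w=z-x$ and $R=R_p(x)$, and each $y_i$ is a constant times
$\sqrt{1+w/(x+1/i)}$.
\item[(II)] The set $|1+iz|<s_p$, where $s_p=|4\cdot n!|_p$ for $p$ finite and
$s_\infty=1/n$. Here $w=y_i$ and $R=\sqrt{s_p}$, because
$1+jz=\frac{i-j}{i}\bigl(1+\frac{j}{i-j}y_i^2\bigr)$ for $j\ne i$. The involution
$\gamma_i$ acts on each component by $w\mapsto-w$.
\item[(III)] For $p=\infty$, the set $1<|z|\le\infty$, with $w=z^{-1/2}$ and
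$R=1$.
\end{itemize}
For algebraic $x$, the definitions give
\begin{equation}\label{radii}
\sum_v\log\frac1{R_v(x)}\ll n(h(x)+\log n),\qquad
\sum_p\log\frac1{s_p}\ll n\log n .
\end{equation}

\section{A Mumford inequality with small error}

We use potential theory on $C(\bC)$ and, for finite $p$, on the Berkovich curve
attached to $C$ over $\bC_p$ (see \cite{Th}, and \cite{BR} for the line). The
operator $dd^c$ is normalized by $dd^c\log|f|=\delta_{\operatorname{div}f}$.

N\'eron's formula (see \cite{Gr} and \cite{Th}) reads as follows. Let $A$ and
$B$ be divisors of degree zero with disjoint supports, and let $\varphi_v$
satisfy $dd^c\varphi_v=-\delta_B$ at each $v$. Then
$\langle A,B\rangle=-\sum_v\varphi_v(A)$. This fixes our normalization of the
N\'eron--Tate product.

On the line put
$$\psi_p(z)=\begin{cases}
\frac12\log(1+|z|^2)&\text{if }p=\infty,\\
\log\max(|z|,p^{-3})+\frac32\log p&\text{if }p\le n,\\
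\log^+|z|&\text{if }n<p<\infty,\end{cases}$$
and $\lambda_p(x,x')=\psi_p(x)+\psi_p(x')-\log|x-x'|$. On the affine line,
$\omega_p=dd^c\psi_p$ is a probability measure. It is the spherical measure if
$p=\infty$. Otherwise it is the Dirac mass at the point $\xi_p$ attached to the
disc $|z|\le p^{-3}$, respectively $|z|\le1$, and $\lambda_p(\xi_p,x')=0$. The
function $h^*(P)=\sum_v\psi_v(z(P))$ is $h(P)+O(n)$.

For an unramified point $Q$, let $g_p(\cdot,Q)$ be the unique function on $C$
with
$$dd^cg_p(\cdot,Q)=\frac1Nz^*\omega_p-\delta_Q,\qquad
\sum_{\eps\in G}g_p(\eps P,Q)=\lambda_p(z(P),z(Q)).$$
The second condition only fixes the additive constant, since both sides have the
same Laplacian. For distinct unramified algebraic points put
$\Gamma(P,Q)=\sum_vg_v(P,Q)$. Then
\begin{equation}\label{neron}
\langle P,Q\rangle=\frac{h^*(P)+h^*(Q)}N-\Gamma(P,Q).
\end{equation}
To see this, take $A=P-z^*(a)/N$ and $B=Q-z^*(b)/N$ with general $a,b\in\bQ$,
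and $\varphi_v=g_v(\cdot,Q)-\lambda_v(z(\cdot),b)/N$. Then
$$\varphi_v(A)=g_v(P,Q)-\frac1N\bigl(\lambda_v(z(P),b)+\lambda_v(a,z(Q))
-\lambda_v(a,b)\bigr),$$
and \eqref{neron} follows from the product formula.

The main point of this section is that $g_p$ is almost non-negative. The reason
is that a random walk spreads over the $2^n$ sheets of $C$ in a time polynomial
in $n$.

\begin{lem}\label{green}
We have $g_p\ge-c_p/N$, where $c_p=0$ for $n<p<\infty$, $c_p\ll n^2$ for
$p\le n$, and $c_\infty\ll n^5$.
\end{lem}

\begin{pf}
Fix $Q$ and put $u=g_p(\cdot,Q)$. For finite $p$, let $\Xi$ be the fibre over
$\xi_p$. The function $u$ is superharmonic outside $\Xi$, so it takes its minimum
on $\Xi$. Also $\sum_{\eps}u(\eps\xi)=0$ for $\xi\in\Xi$. If $p>n$, then $\Xi$ is
one point by good reduction, and so $u\ge0$.

Suppose that $p\le n$. All the $\sqrt{1+iz}$ converge on $|z|\le p^{-3}$, so $G$
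acts simply transitively on $\Xi$. For a function $f$ on $\Xi$, let $\tilde f$ be
its continuous extension which is harmonic outside $\Xi$, and put
$Lf=-dd^c\tilde f$, viewed as a function on $\Xi$. The matrix $L$ is symmetric,
kills the constants and commutes with $G$. By the maximum principle its
off-diagonal entries are non-positive. So $e^{-\tau L}$ preserves probability
vectors for $\tau\ge0$.

Identify $\Xi$ with $G$, and let $\chi\ne1$ be a character, with
$L\chi=\kappa_\chi\chi$. The function $|\tilde\chi|$ is $G$-invariant, so it
equals $\phi\circ z$ for a piecewise affine function $\phi$ on the Berkovich
line. This function is subharmonic outside $\xi_p$, and $dd^c\phi$ has mass
$-\kappa_\chi$ at $\xi_p$. Since the line is a tree, all slopes of $\phi$ are at
most $\kappa_\chi$ in absolute value. Now $\phi(\xi_p)=1$. Choose $i$ with
$\chi(\gamma_i)=-1$, and let $\zeta$ be the point attached to the disc
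$|1+iz|\le|8\cdot n!|_p$. By (II), $\gamma_i$ fixes the points above $\zeta$, so
$\phi(\zeta)=0$. The distance from $\xi_p$ to $\zeta$ is at most
$O(\log n)-\log|n!|_p\ll n$. Hence $\kappa:=\min_{\chi\ne1}\kappa_\chi\gg1/n$.

Let $f=u|_\Xi$. The function $u-\tilde f$ is non-negative and vanishes on $\Xi$,
so its Laplacian is $\nu-\delta_Q$ for a probability vector $\nu$ on $\Xi$. Thus
$Lf=\nu-1/N$. As $f$ has sum zero,
$$f=\int_0^\infty\Bigl(e^{-\tau L}\nu-\frac1N\Bigr)\,d\tau .$$
Each entry of the integrand is at least $-1/N$, and is at most $e^{-\kappa\tau}$
in absolute value. Splitting the integral at $\tau=n/\kappa$ gives
$f\ge-(n+1)/(\kappa N)$, as required.

Finally let $p=\infty$. Give $C(\bC)$ the pull-back of the round metric of area
one, which has conical points at the ramification points. Let $K_\tau$ be the
heat kernel of its Friedrichs Laplacian $L$, scaled so that
$(Lf)\,z^*\omega_\infty=-dd^cf$. Then $K_\tau\ge0$, and
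$\sum_\eps K_\tau(\eps P,Q)$ is the heat kernel of the sphere. In particular
$K_1(P,P)\ll1$. If $\kappa$ is the least positive eigenvalue of $L$, the spectral
expansion gives $|K_\tau-1/N|\ll e^{-\kappa(\tau-1)}$ for $\tau\ge1$.

The function $\int_0^\infty(K_\tau(\cdot,Q)-1/N)\,d\tau$ has the same Laplacian
as $u$ and has mean zero. The mean of $u$ is non-negative, because
$\lambda_\infty\ge0$. So $u$ is at least this integral. Splitting it at
$\tau=1+n/\kappa$ gives $u\ge-O(1+n/\kappa)/N$.

It remains to show that $\kappa\gg n^{-4}$. Take a real eigenfunction $f$ for
$\kappa$ on which $G$ acts by a character $\chi$. If $\chi=1$, then $f$ comes
from the sphere and $\kappa\gg1$. Otherwise choose $i$ with $\chi(\gamma_i)=-1$,
and write $|f|=\phi\circ z$. Then $\phi$ has the same Rayleigh quotient as $f$;
let $\mathcal E$ be its Dirichlet integral. In the disc
$B=\{|z+1/i|<n^{-2}\}$, the function $f$ changes sign when continued once around
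the centre. Wirtinger's inequality on each concentric circle gives
$\int_B\phi^2\,d\omega_\infty\ll\mathcal E$. If $m$ is the mean of $\phi$, the
Poincar\'e inequality on the sphere gives
$\int(\phi-m)^2\,d\omega_\infty\ll\mathcal E$. Hence
$m^2\omega_\infty(B)\ll\mathcal E$, and so
$\int\phi^2\,d\omega_\infty\ll n^4\mathcal E$.
\end{pf}

A standard disc $\Omega$ has its own Green function $g_\Omega$, equal to
$$\log\frac{R}{|w-w'|}\quad(p\text{ finite}),\qquad
\log\frac{|R^2-w\overline{w'}|}{R\,|w-w'|}\quad(p=\infty).$$

\begin{cor}\label{disc}
There are numbers $c'_p\ge c_p$ with $\sum_pc'_p\ll n^5$ such that
$$g_p(P,Q)\ge g_\Omega(P,Q)-c'_p/N$$
for all distinct unramified points $P,Q$ of a standard disc $\Omega$.
\end{cor}

\begin{pf}
The function $g_p(\cdot,Q)-g_\Omega(\cdot,Q)-\psi_p(z(\cdot))/N$ is harmonic on
$\Omega$; in case (III) replace $\psi_\infty$ by $\psi_\infty-\log|z|$. By Lemma
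\ref{green} and the minimum principle, the inequality holds with $c'_p$ equal to
$c_p$ plus a bound for the oscillation of $\psi_p$ on $z(\Omega)$. In cases (I)
and (II), $z(\Omega)$ is an open disc of radius at most $1$. So the oscillation
is $0$ for $n<p<\infty$, at most $3\log p$ for $p\le n$, and $O(1)$ for
$p=\infty$.
\end{pf}

The half discs $|w|\le R/2$ of types (II) and (III) cover the part of $C(\bC)$
where $|z|\ge4$ or $|z+1/i|\le1/(4n^2)$ for some $i$. Elsewhere
$R_\infty(z)\ge1/(4n^2)$. So we can partition $C(\bC)$ into $O(n^4N)$
\emph{cells}, each contained in such a half disc of type (I), (II) or (III). Two
points in one cell satisfy $g_\Omega\ge\log(5/4)>1/5$. For a closed point $D$,
let $\mu(D)$ be the vector that lists the number of complex points of $D$ in each
cell.

\begin{prop}\label{mumford}
Let $D\ne D'$ be unramified closed points of degrees $d$ and $d'$. Then
$$\langle D,D'\rangle+\frac15\,\mu(D)\cdot\mu(D')\le
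\frac{dd'}N\bigl(h(D)+h(D')+O(n^5)\bigr).$$
\end{prop}

\begin{pf}
Sum \eqref{neron} over $P\in D$ and $Q\in D'$. The archimedean part of
$\sum\Gamma(P,Q)$ is the sum of $g_\infty$ over all pairs of complex points of
$D$ and $D'$. Apply Corollary \ref{disc} to the pairs lying in one cell, and
Lemma \ref{green} to all other terms.
\end{pf}

\begin{lem}\label{norm}
If $D$ is a closed point of degree $d\le\theta_n$ and height $h\ge n^2$, then
$\|D\|^2\ge dh/4$.
\end{lem}

\begin{pf}
The point $D$ is unramified, so its stabilizer in $G$ has order at most $d<N$.
Choose $i$ with $\gamma_iD\ne D$, and let $P\in D$. On a disc of type (II) we
have $g_\Omega(w,-w)\ge\log(R/|w|)$. So Corollary \ref{disc}, Lemma \ref{green}
and \eqref{radii} give
$$\Gamma(P,\gamma_iP)\ge\frac12\sum_v\log^+\frac{s_v}{|1+iz(P)|_v}-O(1)
\ge\frac h2-O(n\log n).$$
All other pairs in $D\times\gamma_iD$ have $\Gamma\ge-O(n^5)/N$. By
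\eqref{neron},
$$\|D\|^2\ge-\langle D,\gamma_iD\rangle\ge
d\Bigl(\frac h2-O(n\log n)\Bigr)-\frac{d^2}N\bigl(2h+O(n^5)\bigr)\ge\frac{dh}4.
\qedhere$$
\end{pf}

\section{A Vojta inequality in mean square}

For points of large and very different heights, Vojta's inequality bounds
$\langle P,Q\rangle$ from above by a constant times $\sqrt{n\,h(P)h(Q)/N}$. We
show that the same bound holds for the Euclidean norm of all the $N$ numbers
$\langle P,\eps Q\rangle$ together.

\begin{prop}\label{vojta}
Let $P,Q\in C(\overline\bQ)$ satisfy $h(P)\ge N^{10}$ and $h(Q)\ge N^{10}h(P)$.
Then
$$\sum_{\eps\in G}\langle P,\eps Q\rangle^2\ll\frac nN\,h(P)\,h(Q).$$
\end{prop}

We will use Roth's lemma in two variables \cite[Lemma 6.3.7]{BG}. The index of a
function at a point, with respect to weights $(e_1,e_2)$, is the least value of
$j_1/e_1+j_2/e_2$ for which its Taylor coefficient of order $(j_1,j_2)$ is not
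zero.

\begin{lem}[Roth]\label{roth}
Let $W\in\overline\bQ[z,z']$ be non-zero, with partial degrees at most
$e_1,e_2\ge1$. Let $x,x'\in\overline\bQ$ and $0<\sigma\le1/2$. If
$e_2\le\sigma e_1$ and
$$\min(e_1h(x),e_2h(x'))\ge\sigma^{-1}(h(W)+8e_1),$$
then $W$ has index at most $4\sqrt\sigma$ at $(x,x')$.
\end{lem}

\begin{proof}[\normalfont\bfseries Proof of Proposition \ref{vojta}]
Write $x=z(P)$, $x'=z(Q)$, $h=h(P)$, $h'=h(Q)$ and $E=\sqrt{nhh'/N}$. Note that
$nh\le E$. The numbers $\langle P,\eps Q\rangle$ have sum zero, so it is enough to
prove that
\begin{equation}\label{goal}
\sum_\eps a_\eps\langle P,\eps Q\rangle\le O(E)
\end{equation}
for all rational $a_\eps$ with $\sum a_\eps=0$ and $\sum a_\eps^2\le1$. Put
$m_\eps=1-a_\eps\in[0,2]$.

\smallskip\noindent\emph{Step 1: reduction to local distances.}
Put $\ell_v=\log^+(R_v(x)/|x-x'|_v)$. If $\ell_v>0$, there is a unique
$\eps(v)\in G$ such that $\eps(v)Q$ lies in the disc of type (I) centred at $P$.
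Let $L_\eps$ be the part of $\sum_v\ell_v$ coming from the $v$ with
$\eps(v)=\eps$. By Corollary \ref{disc} and Lemma \ref{green},
$\Gamma(P,\eps Q)\ge L_\eps-O(n^5)/N$. On the other hand, \eqref{neron} and
\eqref{radii} give
$$\sum_\eps\Gamma(P,\eps Q)=h+h'+O(n),\qquad
\sum_\eps L_\eps\ge h(x-x')-O(nh)\ge h'-O(nh).$$
Therefore $\sum_\eps|\Gamma(P,\eps Q)-L_\eps|\ll nh$. Using \eqref{neron} again,
\begin{equation}\label{reduce}
\sum_\eps a_\eps\langle P,\eps Q\rangle=-\sum_\eps a_\eps\Gamma(P,\eps Q)
=\sum_\eps m_\eps L_\eps-h'+O(nh).
\end{equation}

\smallskip\noindent\emph{Step 2: the divisor.}
Choose rational $\delta_1,\delta_2$ with $\delta_1h$ and $\delta_2h'$ in
$[E,2E]$. Then
$$\delta_1\delta_2\ge n/N,\qquad \delta_1\ge N^4,\qquad\delta_2\le1,\qquad
\delta_2/\delta_1\le2N^{-10}.$$
On $C\times C$ we use the coordinates $z,y_i$ and $z',y'_i$. Let $F_1,F_2$ be the
two pull-backs of $F$, and let $\Delta_\eps$ be the graph of $\eps$, on which
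$y_i=\eps_iy'_i$. The divisor of $z-z'$ is $\sum\Delta_\eps-F_1-F_2$, so
$$V:=(1+\delta_1)F_1+(1+\delta_2)F_2-\sum m_\eps\Delta_\eps\ \sim\
\delta_1F_1+\delta_2F_2+\sum a_\eps\Delta_\eps .$$
We have $F_j^2=0$, $F_1F_2=N^2$, $F_j\Delta_\eps=N$, and
$$\Delta_\eps^2=-(n-3)N/2,\qquad
\sum_{\eta\ne\eps}\Delta_\eps\Delta_\eta=(n+1)N/2 .$$
So the matrix $(\Delta_\eps\Delta_\eta)$ has operator norm at most $nN$. Since
$\sum a_\eps=0$, we get $V^2\ge2N^2\delta_1\delta_2-nN\ge nN$ and
$V(F_1+F_2)>0$. By Riemann--Roch,
\begin{equation}\label{RR}
\dim H^0(C\times C,qV)\ge q^2nN/3
\end{equation}
for all sufficiently large and divisible integers $q$. We take $q$ large in terms
of all the other data.

\smallskip\noindent\emph{Step 3: a small section.}
Put $y_T=\prod_{i\in T}y_i$. Decomposing under $G$ shows that $H^0(C,eF)$ has as
a basis the monomials $z^by_T$ with $b\ge0$ and $b+|T|/2\le e$. We say that the
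elements of $H^0(C\times C,eF_1+e'F_2)$ have bidegree at most $(e,e')$. They are
combinations of the monomials $z^by_Tz'^{\,b'}y'_{T'}$. Let $\|\cdot\|_1$ be the
sum of the absolute values of the coefficients, each multiplied by
$(n+1)^{(|T|+|T'|)/2}$. This norm is submultiplicative, because $y_i^2=1+iz$.

An element $\Phi$ of $H^0(qV)$ is a function of bidegree at most
$(q+q\delta_1,q+q\delta_2)$ that vanishes to order at least $qm_\eps$ along each
$\Delta_\eps$. The function $\Psi_\eps=\prod_i(y_i+\eps_iy'_i)$ vanishes along
every $\Delta_\eta$ with $\eta\ne\eps$, but not along $\Delta_\eps$. So the
vanishing conditions are equivalent to equations
\begin{equation}\label{system}
\Phi\,\Psi_\eps^{qm_\eps}=(z-z')^{qm_\eps}\,\Theta_\eps\qquad(\eps\in G),
\end{equation}
where $\Theta_\eps$ has bidegree at most $(qn+q\delta_1,qn+q\delta_2)$.

Regard \eqref{system} as a linear system in the coefficients of $\Phi$ and the
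$\Theta_\eps$. It has $O(q^2nN^3\delta_1)$ unknowns, and its entries are integers
of size $\exp(O(qn\log n))$. By \eqref{RR}, the number of unknowns is
$O(N^2\delta_1)$ times the dimension of the space of solutions. Siegel's lemma
\cite[Lemma 2.9.1]{BG}, applied to a maximal independent set of the equations,
gives a non-zero integer solution with
\begin{equation}\label{small}
\log\|\Phi\|_1,\ \log\|\Theta_\eps\|_1\ \ll\ qN^3\delta_1 .
\end{equation}
Here $\Phi\ne0$, since $\Phi$ determines the $\Theta_\eps$.

\smallskip\noindent\emph{Step 4: the index.}
The product of the $N^2$ translates of $\Phi$ by $G\times G$ lies in
$\bZ[z,z']$. It vanishes on the diagonal to order at least
$N\sum qm_\eps=qN^2$. So it equals $(z-z')^{qN^2}W$, where $W\in\bZ[z,z']$ is
non-zero with partial degrees at most $e_1=qN^2\delta_1$ and $e_2=qN^2\delta_2$.
By \eqref{small} and Gelfond's inequality, $h(W)\ll N^3e_1$. Also
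$\min(e_1h,e_2h')\ge e_1h/2\ge N^{10}e_1/2$. Hence Lemma \ref{roth} applies with
$\sigma=N^{-6}$.

The functions $z-x$ and $z'-x'$ are local coordinates at $(P,Q)$, the index is
additive on products, and $x\ne x'$. So $\Phi$ has index at most $4N^{-3}$ at
$(P,Q)$. Let $(j_1,j_2)$ attain the index, and let $\partial$ denote the Taylor
coefficient of this order at $(P,Q)$. Then $\beta:=\partial\Phi\ne0$, and
\begin{equation}\label{index}
j_1h+j_2h'\le8qE/N .
\end{equation}
All Taylor coefficients of $\Phi$ of smaller weight vanish, so \eqref{system}
gives
\begin{equation}\label{beta}
\beta\,\Psi_\eps(P,Q)^{qm_\eps}=(x-x')^{qm_\eps}\,\partial\Theta_\eps .
\end{equation}

\smallskip\noindent\emph{Step 5: the product formula.}
Apply Cauchy's inequality to $\Phi$ on the product of the discs of type (I)
centred at $P$ and $Q$. Their radii are at most $1$, so we obtain
$\log|\beta|_v\le A_v$, where
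\begin{multline*}
A_v=q(1+\delta_1)\log^+|x|_v+q(1+\delta_2)\log^+|x'|_v\\
-j_1\log R_v(x)-j_2\log R_v(x')+t_v .
\end{multline*}
Here $t_v=0$ for finite $v$, and $t_v\ll qN^3\delta_1$ for archimedean $v$, by
\eqref{small}.

If $\ell_v>0$, we use instead \eqref{beta} with $\eps=\eps(v)$, and apply
Cauchy's inequality to $\Theta_\eps$. In this case $|x-x'|_v\le e^{-\ell_v}$. So
$\log^+|x'|_v\le\log^+|x|_v$, with $\log2$ added if $v$ is archimedean. Thus the
larger bidegree of $\Theta_\eps$ costs at most $2qn\log^+|x|_v$, after enlarging
the archimedean $t_v$. By \eqref{sqrt},
$|\Psi_\eps(P,Q)|_v\ge\prod_i\min(1,|2|_v)|y_i(P)|_v$. Therefore
$$\log|\beta|_v\le A_v-qm_{\eps(v)}\ell_v+2q\Bigl(n\log^+|x|_v
+n\log^+\frac1{|2|_v}+\sum_i\log^+\frac1{|y_i(P)|_v}\Bigr).$$
The bracket is non-negative, and its sum over all $v$ is $O(nh)$. Note that it
does not involve the larger height $h'$.

Now sum over all $v$, using $\sum_v\log|\beta|_v=0$, \eqref{radii} and
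\eqref{index}, and divide by $q$. We get
$$\sum_\eps m_\eps L_\eps\le(1+\delta_1)h+(1+\delta_2)h'
+O\bigl(nh+N^3\delta_1+nE/N\bigr)=h'+O(E).$$
With \eqref{reduce}, this proves \eqref{goal}.
\end{proof}

\section{Counting the points of low degree}

We need a bound for sets of vectors whose mutual angles are almost obtuse. Its
proof, by the trace of a cube, is a known device in spectral graph theory and
coding theory; compare \cite{BRST}.

\begin{lem}\label{cube}
Let $u_1,\dots,u_M$ be unit vectors in $\bR^\rho$ with $u_i\cdot u_j\le\alpha$
for $i\ne j$, where $\alpha\ge0$ and $\alpha^3M^2\le1$. Then
$$M^2/\rho\le\sum_{i,j}(u_i\cdot u_j)^2\le12M .$$
The first inequality holds for all unit vectors.
\end{lem}

\begin{pf}
Let $B$ be the Gram matrix. The middle term is $\tr B^2$, and the first
inequality is Cauchy--Schwarz for the at most $\rho$ non-zero eigenvalues of $B$.

Let $U$ be the matrix with all entries $1$, and put $A=I+\alpha U-B$. Since $B$
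is positive semidefinite, the largest eigenvalue of $A$ is at most
$1+\alpha M\le2M^{1/3}$, and the others are at most $1$. So the cubes of its
positive eigenvalues add up to at most $9M$. The entries of $A$ are non-negative,
so $\tr A^3\ge0$. Hence $\tr|A|^3\le18M$. The triangle inequality for the norm
$(\tr|\cdot|^3)^{1/3}$, applied to $B=I+\alpha U-A$, gives $\tr B^3\le125M$.
Finally $(\tr B^2)^2\le\tr B\cdot\tr B^3\le125M^2$.
\end{pf}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{count}]
There are $O(nN)$ ramification points, and we discard them. All closed points
below have degree at most $\theta_n$.

Consider first those of height less than $n^2$. To such a point $D$, of degree
$d$, attach the vector $([D],\mu(D)/\sqrt5)$. Its squared norm is at least $d/5$.
By Lemma \ref{rank}, these vectors lie in a space of dimension $\rho\ll n^4N$.
By Proposition \ref{mumford}, the corresponding unit vectors have mutual products
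at most
$$\alpha=O(n^5\theta_n/N)=O(n^{-3}N^{-2/3}).$$
Since $\alpha^3(13\rho)^2\ll1/n$, Lemma \ref{cube} shows that there cannot be
$13\rho$ of them. So there are $O(n^4N)$ such points.

For $j\ge0$, let $\mathcal W_j$ be the set of points with
$2^jn^2\le h(D)<2^{j+1}n^2$. This set is stable under $G$. For its elements put
$u_D=[D]/\|D\|\in J(\bQ)\otimes\bR$. By Proposition \ref{mumford} and Lemma
\ref{norm}, distinct points of $\mathcal W_j$ satisfy
$u_D\cdot u_{D'}\le O(n^3\theta_n/N)$. As before, Lemmas \ref{rank} and
\ref{cube} give first $\#\mathcal W_j<13n^2N$, and then
\begin{equation}\label{inside}
\sum_{D,D'\in\mathcal W_j}(u_D\cdot u_{D'})^2\le12\,\#\mathcal W_j .
\end{equation}
In particular, the sets $\mathcal W_j$ with $j<10n$ contain $O(n^3N)$ points in
all.

Now take finitely many $j\ge10n$, all in one residue class modulo $10n+1$. Let
$\mathcal W$ be the union of the corresponding sets, and $M=\#\mathcal W$. If
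$D,D'\in\mathcal W$ lie in different sets $\mathcal W_j$, then Proposition
\ref{vojta} applies, in one order or the other, to each pair in $D\times D'$. By
the triangle inequality and Lemma \ref{norm},
$$\sum_{\eps\in G}(u_D\cdot u_{\eps D'})^2\ll
\frac{(dd')^2\,n\,h(D)h(D')/N}{dd'\,h(D)h(D')}\le\frac{n\theta_n^2}N,$$
where $d,d'$ are the degrees. So the average of $(u_D\cdot u_{D'})^2$ over the
$G$-orbit of $D'$ is $O(n\theta_n^2/N^2)$. Together with \eqref{inside}, this
gives
$$\frac{M^2}{n^2N}\le\sum_{D,D'\in\mathcal W}(u_D\cdot u_{D'})^2
\le12M+O\Bigl(\frac{n\theta_n^2}{N^2}\Bigr)M^2 .$$
For large $n$ the last term is at most half of the left side, so $M\le24n^2N$.
This does not depend on how many $j$ were taken. Adding over the residue classes,
the sets $\mathcal W_j$ with $j\ge10n$ also contain $O(n^3N)$ points in all.
\end{proof}

\section{Proof of the main result}

Fix $n_0$ such that, for $n\ge n_0$, Theorem \ref{count} holds and
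$\theta_{n+1}\ge\frac65\theta_n$. Let $n(d)$ be the least $n\ge n_0$ with
$d\le\theta_n$. For $d\ge2$,
$$n(d)=3\log_2d+24\log_2\log_2d+O(1).$$
Write $[d]_2$ for the largest power of $2$ dividing $d$.

\begin{lem}\label{orbits}
Let $n\ge n_0$ and $Y\ge1$. The closed points of $C_n$ whose degree $e$ satisfies
$e\le\theta_n$ and $[e]_2\le Y$ form $O(Yn^4)$ orbits under $G$.
\end{lem}

\begin{pf}
The stabilizer $H$ of such a closed point acts on its $e$ geometric points, with
orbits of size $\#H$ or $\#H/2$. As $H$ is a $2$-group, $\#H\le2[e]_2\le2Y$. So
each $G$-orbit contains at least $2^n/(2Y)$ closed points. Now apply Theorem
\ref{count}.
\end{pf}

Thus few degrees occur. We also need to know that none of them is very small.

\begin{lem}\label{crude}
For every $d\ge1$ we have $S(d)\ll[d]_2(\log2d)^4$.
\end{lem}

\begin{pf}
Let $a,a+r,\dots,a+mr$ be squares in a field of degree $d$, with $r\ne0$, and put
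$n=n(d)$. For $0\le j\le m-n$, the terms with indices $j,\dots,j+n$ give a point
of $C_n$ with $1/z=a/r+j$. Its degree divides $d$. The numbers $a/r+j$ have
different traces, so no two are conjugate. Hence the corresponding closed points
lie in different $G$-orbits, and Lemma \ref{orbits} gives
$m-n+1\le O([d]_2\,n^4)$.
\end{pf}

We can now prove the upper bound. Call $d$ \emph{exceptional} if
$S(d)>n(d)+1$. Every large $d$ which is not exceptional satisfies the upper bound
of the main result. If $d$ is exceptional and $n=n(d)$, then $d\le\theta_n$, and
$d$ is a multiple of the degree $e$ of a non-trivial closed point of $C_n$.
Suppose also that $[d]_2\le Y$. By Lemma \ref{orbits}, there are $O(Yn^4)$
possible values of $e$. Each of them has $S(e)>n$, so Lemma \ref{crude} gives
$e\gg\exp(c_1(n/Y)^{1/4})$ for an absolute $c_1>0$. Hence the number of
exceptional $d$ with $n(d)=n$ and $[d]_2\le Y$ is
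\begin{equation}\label{exc}
\ll\ \theta_n\,Yn^4\exp\bigl(-c_1(n/Y)^{1/4}\bigr).
\end{equation}

At most $\theta_n/Y$ integers $d\le\theta_n$ have $[d]_2>Y$. Taking
$Y=n/(\log n)^5$, we find $O(\theta_n(\log n)^5/n)$ exceptional $d$ with
$n(d)=n$. Now sum over $n\le n(X)$. The $\theta_n$ grow geometrically and
$\theta_{n(X)}\ll X$, so the total is $O(X(\log\log X)^5/\log X)$.

For odd $d$ we sum \eqref{exc} with $Y=1$ instead. If $d$ is an odd prime, then
$e=d$, since $e=1$ is excluded by the theorem of Fermat and Euler. So there are
$O(n^4)$ exceptional primes for each $n$, and $O((\log X)^5)$ up to $X$.

The lower bound holds for all large $d$. Put
$n=\lfloor\log_2d-\log_2\log_2d\rfloor$. Then $d\ge n2^n$, which is more than
twice the genus of $C_n$. Let $P_0$ be a trivial point. By Riemann--Roch there is
a function in $\bQ(C_n)$ whose polar divisor is exactly $dP_0$. By Hilbert's
irreducibility theorem, one of its fibres is a closed point of degree $d$. This
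point is not trivial, so $S(d)\ge n+2$.

Finally, let $p_j$ be the $j$-th prime. The field
$\bQ(\sqrt{-1},\sqrt{p_1},\dots,\sqrt{p_{j-1}})$ has degree $2^j$, and all
integers of absolute value less than $p_j$ are squares in it. So
$S(2^j)\ge2p_j=(2+o(1))j\log j$. This completes the proof of the main result.

\section{Further remarks and conjectures}

The constants in the main result are effective, but the proof does not list the
exceptional degrees, because it does not bound the heights of the points it
counts.

We have not determined the leading constant. The factor $3$ comes from the
hypothesis $\alpha^3M^2\le1$ in Lemma \ref{cube}. We conjecture that
$S(d)\sim\log_2d$ as $d$ tends to infinity through the odd integers.

Nor have we determined the maximal order of $S(d)$. When $d$ is a power of $2$, a
closed point of degree $d$ may be fixed by $d$ sign changes, and Lemma
\ref{crude} is then weak. We conjecture that the multiquadratic examples above
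give the true order, so that $S(d)\ll\log d\,\log\log d$ for all $d\ge3$.

Xarles also defines the analogous constant $S(d,k)$ for $k$-th powers. For even
$k$, every $k$-th power is a square, so our upper bound applies to $S(d,k)$ as it
stands. For odd $k$ we expect the method to carry over to the curves
$y_i^k=1+iz$ over the $k$-th cyclotomic field, but we have not proved this.

\end{document}
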